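\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Fl}{\mathcal F}

\begin{document}

\title{Holomorphic sections, Hermitian forms and a sharp area--index inequality for surfaces of constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We prove that the Willmore energy of a closed orientable surface of constant mean curvature in a three-dimensional space form is at most $2\pi(\Ind+1)$, where $\Ind$ is the Morse index. The genus is arbitrary, equality holds only for round spheres, and the coefficient $2\pi$ remains optimal for large index in the three-sphere.

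\section{Introduction}

Let $\Sigma$ be a closed connected oriented surface of genus $g$, immersed with constant mean curvature $H$ in the simply connected three-dimensional space form of curvature $c$. Here $H$ is the average of the principal curvatures. Denote the second fundamental form by $A$, and let $\Delta=\operatorname{div}\nabla$. The {\it Morse index} $\Ind(\Sigma)$ is the number of negative eigenvalues of the Jacobi operator
$$-\Delta-|A|^2-2c\,.$$
The index with respect to volume preserving variations is either $\Ind(\Sigma)$ or $\Ind(\Sigma)-1$. The scale invariant measure of the size of $\Sigma$ is its Willmore energy
$$W(\Sigma)=(H^2+c)\Area(\Sigma)\,.$$

The only such surfaces that are stable under volume preserving variations are the round spheres (\cite{BdC}, \cite{BdCE}). They have $\Ind=1$ and $W=4\pi$. We consider the problem of finding the optimal bound for $W$ when the index is arbitrary.

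For index one, area bounds come from balancing a meromorphic function by a M\"obius transformation. This method is due to Hersch \cite{Hersch} and Yang and Yau \cite{YY}, and was applied to stable surfaces in \cite{CY} and \cite{RR}. For index $k$, one can use upper bounds for the $k$-th eigenvalue of the Laplacian. The estimate $\lambda_k\Area\le 8\pi k\lfloor (g+3)/2\rfloor$ of Karpukhin, Nadirashvili, Penskoi and Polterovich (\cite{KNPP1}, \cite{KNPP2}) gives
\begin{equation}\label{old}
W(\Sigma)\le 2\pi\Big(\Ind(\Sigma)\Big\lfloor\frac{g+3}{2}\Big\rfloor+1-g\Big)\,.
\end{equation}
This bound deteriorates as the genus grows, and it becomes quadratic when the genus is comparable to the index. The covering methods of \cite{Kor}, \cite{GNY} and \cite{Has} give linear estimates with constants that are not sharp. We also mention the bounds for the genus in terms of the index (\cite{CO}, \cite{AH}), the area bounds for embedded surfaces obtained by compactness \cite{BST}, and the upper bounds for the index in \cite{SS}.

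We remove the dependence on the genus from (\ref{old}) and find the optimal coefficient.

\begin{theorem}\label{main}
Let $\Sigma$ be a closed connected oriented surface immersed with constant mean curvature in $\R^3$, $\mathbb S^3$ or $\mathbb H^3$. Then
\begin{equation}\label{ineq}
W(\Sigma)\le 2\pi\,(\Ind(\Sigma)+1)\,,
\end{equation}
with equality if and only if $\Sigma$ is a round sphere.

For every large integer $m$ there is an embedded torus $\Sigma_m\subset\mathbb S^3$ of constant mean curvature such that
\begin{equation}\label{sharp}
\Ind(\Sigma_m)\le 2m+2\,,\qquad W(\Sigma_m)\ge 4\pi m-O(1/m)\,.
\end{equation}
In particular, the coefficient $2\pi$ cannot be lowered, whatever additive constant is allowed.
\end{theorem}

The last assertion concerns $\mathbb S^3$. We do not decide whether a smaller coefficient is possible for surfaces of large index in $\R^3$ or $\mathbb H^3$, nor do we find the best additive constant for non-spherical surfaces. A version of (\ref{ineq}) holds in every Riemannian three-manifold; see Theorem \ref{general} in the last section.

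The proof uses a line bundle whose curvature is prescribed by the potential of the Jacobi operator. To a pair of holomorphic sections we attach three test functions that are {\it quadratic} in the sections. The orthogonality conditions then become equations for Hermitian forms on a finite-dimensional space. We solve them by combining the Andreotti--Frankel proof of the Lefschetz theorem with a Borsuk--Ulam argument. The genus enters once through the Riemann--Roch theorem and once through the Gauss--Bonnet theorem, and the two contributions cancel.

\section{Test functions from holomorphic sections}

In this section $\Sigma$ is any closed connected oriented Riemannian surface, regarded as a Riemann surface. Integrals are taken with respect to area.

\subsection{Line bundles with prescribed curvature}

Let $L$ be a holomorphic line bundle over $\Sigma$ with a Hermitian metric. Define its curvature function $\Theta$ by
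$$\Delta\log|e|^2=-\Theta\,,$$
where $e$ is any local holomorphic section without zeros. With this normalization,
$$\int_\Sigma\Theta=4\pi\deg L\,.$$
Multiplying the metric by $e^{-h}$ replaces $\Theta$ by $\Theta+\Delta h$. Hence every smooth real function with integral $4\pi\deg L$ is the curvature function of some Hermitian metric on $L$.

We will also use the Riemann--Roch inequality
\begin{equation}\label{RR}
\dim H^0(\Sigma,L)\ge \deg L-g+1\,.
\end{equation}

\subsection{An integral identity}

Given linearly independent sections $s,t\in H^0(\Sigma,L)$, put
\begin{equation}\label{deff}
f=\big(|s|^2-|t|^2,\ 2\Re\langle s,t\rangle,\ 2\Im\langle s,t\rangle\big)\,,\qquad \phi=|s|^2+|t|^2\,.
\end{equation}
Both $f:\Sigma\to\R^3$ and $\phi$ are smooth, and $|f|=\phi$. The classical test map of \cite{Hersch} and \cite{YY} is $f/\phi$. We use $f$ itself.

\begin{lemma}\label{identity}
One has
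\begin{equation}\label{id}
\int_\Sigma|\nabla f|^2=2\int_\Sigma\Theta\,\phi^2-3\int_\Sigma|\nabla\phi|^2\,.
\end{equation}
\end{lemma}

\begin{proof}
On the dense open set $\{t\ne0\}$, the function $q=s/t$ is holomorphic, and $F=f/\phi$ is the composition of $q$ with the inverse stereographic projection. In a local conformal coordinate, the energy density of $F$ is $8|q'|^2(1+|q|^2)^{-2}$, while the Laplacian of $\log(1+|q|^2)$ is $4|q'|^2(1+|q|^2)^{-2}$. Since $\phi=|t|^2(1+|q|^2)$, we obtain
\begin{equation}\label{energy}
|\nabla F|^2=2\Delta\log(1+|q|^2)=2\Delta\log\phi+2\Theta\,.
\end{equation}
As $|F|=1$, it follows that
$$|\nabla f|^2=|\nabla\phi|^2+\phi^2|\nabla F|^2=2\phi\Delta\phi-|\nabla\phi|^2+2\Theta\phi^2\,.$$
The two outer expressions are smooth on $\Sigma$, so they agree everywhere. Integration by parts gives (\ref{id}).
\end{proof}

\section{Hermitian forms and pairs of orthogonal lines}

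The next proposition takes the place of Hersch's balancing lemma. It says that a certain joint rank two numerical range is not empty. Statements of this type are studied in the theory of quantum codes; see \cite{KLV} and \cite{LP} for general results under stronger assumptions on the dimension. The case $k\le3$ is contained in \cite{LPS}.

\begin{prop}\label{forms}
Let $E$ be a complex vector space of dimension $k+1$, $k\ge1$. Let $B_1,\dots,B_k$ be Hermitian forms on $E$, with $B_1$ positive definite. Then there are linearly independent vectors $s,t\in E$ such that
\begin{equation}\label{balanced}
B_j(s,t)=0\,,\qquad B_j(s,s)=B_j(t,t)\,,\qquad j=1,\dots,k\,.
\end{equation}
\end{prop}

For $k=1$, any orthonormal basis will do. From now on we assume $k\ge2$ and identify $(E,B_1)$ with $\C^{k+1}$ and its standard Hermitian product. All homology and cohomology groups have coefficients in $\mathbb Z/2$.

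\subsection{The manifold of orthogonal pairs}

Consider
$$\Fl=\{([s],[t])\in\C P^k\times\C P^k:\ B_1(s,t)=0\}\,.$$
We give the second factor the conjugate complex structure, so that the components of $s$ and of $\bar t$ are holomorphic homogeneous coordinates. Each $B_j(s,t)$ is then a holomorphic polynomial of bidegree $(1,1)$, and $\Fl$ is a compact complex manifold of dimension $2k-1$.

The involution $\tau([s],[t])=([t],[s])$ is antiholomorphic and has no fixed points on $\Fl$. Thus $Y=\Fl/\tau$ is a closed manifold of real dimension $4k-2$. Let $w\in H^1(Y)$ be the class of the double cover $\Fl\to Y$.

\begin{lemma}\label{nonzero}
One has $w^{k-1}\ne0$.
\end{lemma}

\begin{proof}
The map $v\mapsto([1:v],[1:-v])$ sends the unit sphere $S^{k-1}\subset\R^k$ into $\Fl$ and intertwines the antipodal map with $\tau$. The induced map $\R P^{k-1}\to Y$ pulls $w$ back to the generator of $H^1(\R P^{k-1})$, whose $(k-1)$-st power is not zero.
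\end{proof}

The condition $B_j(s,t)\ne0$ is invariant under $\tau$, so it defines an open set $U_j\subset Y$. Put $U=U_2\cup\dots\cup U_k$.

\begin{lemma}\label{vanishing}
One has $H_p(U)=0$ for $p>3k-3$.
\end{lemma}

\begin{proof}
We follow Andreotti and Frankel \cite{AF}, keeping track of the involution. For a nonempty set $I\subset\{2,\dots,k\}$, let $U_I=\bigcap_{j\in I}U_j$. The function
$$\psi_I=\sum_{j\in I}\log\frac{|s|^2|t|^2}{|B_j(s,t)|^2}$$
is invariant under $\tau$ and descends to a smooth function on $U_I$. Each summand is bounded below and tends to $+\infty$ as one approaches the complement of $U_j$. Hence $\psi_I$ is proper and bounded below on $U_I$. The lift of each summand to $\Fl$ is a potential for the product Fubini--Study metric, so the lift of $\psi_I$ is strictly plurisubharmonic.

Morse functions are dense in the strong $C^2$ topology on $U_I$, and the three properties just listed are open in this topology. We may therefore replace $\psi_I$ by a Morse function with the same properties. At a critical point, the Hessian of its lift satisfies
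$$\operatorname{Hess}(v,v)+\operatorname{Hess}(iv,iv)>0\,,\qquad v\ne0\,.$$
A negative subspace thus contains no complex line, and its real dimension is at most $2k-1$. By Morse theory,
\begin{equation}\label{pieces}
H_p(U_I)=0\qquad\text{for }p>2k-1\,.
\end{equation}

Now suppose that $r$ open sets and all their intersections have no homology above degree $d$. Then their union has no homology above degree $d+r-1$. This follows by induction from the Mayer--Vietoris sequence, because the intersection of the last set with the union of the others is a union of $r-1$ sets satisfying the same hypothesis. By (\ref{pieces}), this applies with $d=2k-1$ and $r=k-1$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{forms}}

Define $G:\Fl\to\R^{k-1}$ by
$$G([s],[t])=\Big(\frac{B_j(s,s)}{|s|^2}-\frac{B_j(t,t)}{|t|^2}\Big)_{j=2,\dots,k}\,.$$
Then $G\circ\tau=-G$. Let $O\subset Y$ be the open set on which $G\ne0$. A point of $Y$ outside $O\cup U$, represented by unit vectors $s,t$, is a solution of (\ref{balanced}). Suppose, for a contradiction, that $Y=O\cup U$.

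The map $G/|G|$ induces a map $O\to\R P^{k-2}$, and our double cover restricted to $O$ is the pullback of $S^{k-2}\to\R P^{k-2}$. Consequently, $w^{k-1}$ vanishes on $O$ and comes from a class in $H^{k-1}(Y,O)$. Consider the relative cap product
$$H^{k-1}(Y,O)\otimes H_{4k-2}(Y,O\cup U)\longrightarrow H_{3k-1}(Y,U)\,.$$
The second group on the left is zero. By naturality, the class $w^{k-1}\frown[Y]\in H_{3k-1}(Y)$ maps to zero in $H_{3k-1}(Y,U)$, so it comes from $H_{3k-1}(U)$. This group vanishes by Lemma \ref{vanishing}. Poincar\'e duality now gives $w^{k-1}=0$, contrary to Lemma \ref{nonzero}. \qed

\section{Index and area in space forms}

\subsection{Negative eigenvalues of Schr\"odinger operators}

\begin{prop}\label{schr}
Let $V$ be a smooth real function on a closed connected oriented Riemannian surface $\Sigma$ of genus $g$. If $-\Delta-V$ has exactly $k$ negative eigenvalues, counted with multiplicity, then
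\begin{equation}\label{mass}
\int_\Sigma V\le 8\pi(k+g)\,.
\end{equation}
If $k\ge1$ and equality holds, then $V=|\nabla F|^2$ for a weakly conformal map $F:\Sigma\to\mathbb S^2$.
\end{prop}

\begin{proof}
Write $Q(u)=\int_\Sigma(|\nabla u|^2-Vu^2)$. If $k=0$, then $Q(1)\ge0$, which gives (\ref{mass}).

Let $k\ge1$, and suppose that
$$\int_\Sigma V=8\pi(k+g)+\epsilon\Area(\Sigma)\qquad\text{with }\epsilon\ge0\,.$$
Take any holomorphic line bundle $L$ of degree $k+g$, and give it a Hermitian metric with
$$2\Theta=V-\epsilon\,.$$
By (\ref{RR}), the space $H^0(\Sigma,L)$ contains a subspace $E$ of dimension $k+1$.

Let $u_1,\dots,u_k$ be a real orthonormal basis of eigenfunctions for the negative eigenvalues, with $u_1>0$ the ground state. The Hermitian forms
$$B_j(s,t)=\int_\Sigma u_j\,\langle s,t\rangle\,,\qquad s,t\in E\,,$$
satisfy the assumptions of Proposition \ref{forms}. Choose $s,t$ as in (\ref{balanced}), and define $f=(f_1,f_2,f_3)$ and $\phi$ by (\ref{deff}). Equations (\ref{balanced}) say exactly that each $f_i$ is orthogonal to $u_1,\dots,u_k$. Therefore $Q(f_i)\ge0$. Summing over $i$ and using Lemma \ref{identity}, we get
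$$0\le\int_\Sigma\big(|\nabla f|^2-V\phi^2\big)=-3\int_\Sigma|\nabla\phi|^2-\epsilon\int_\Sigma\phi^2\,.$$
It follows that $\epsilon=0$ and that $\phi$ is a positive constant. This proves (\ref{mass}). Moreover, $F=f/\phi$ is then smooth and weakly conformal, and (\ref{energy}) gives $|\nabla F|^2=2\Theta=V$.
\end{proof}

\begin{Remark}
For $g=0$ and $V>0$, inequality (\ref{mass}) is the theorem of \cite{KNPP1}, which is proved there by means of extremal metrics and harmonic maps.
\end{Remark}

\subsection{Proof of the inequality and of its equality case}

Let $\Sigma$ be as in Theorem \ref{main}, and let $K$ be its Gauss curvature. By the Gauss equation, the potential of the Jacobi operator is
\begin{equation}\label{potential}
V=|A|^2+2c=4(H^2+c)-2K=2(H^2+c)+|A_0|^2\,,
\end{equation}
where $A_0$ is the trace-free part of $A$. The Gauss--Bonnet theorem yields
$$\int_\Sigma V=4W(\Sigma)+8\pi(g-1)\,.$$
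Together with (\ref{mass}), this is (\ref{ineq}).

A round sphere has $W=4\pi$ and index one, so it gives equality. Conversely, assume that equality holds. Then $H^2+c>0$, so $V>0$ by (\ref{potential}), and the index is positive. The map $F$ of Proposition \ref{schr} is weakly conformal with $|\nabla F|^2=V>0$, so it is a local diffeomorphism. It is therefore a covering of $\mathbb S^2$, and hence a diffeomorphism. Thus $g=0$ and $\int_\Sigma V=8\pi$, which gives $W=4\pi$. Integrating the last expression in (\ref{potential}), we find $\int_\Sigma|A_0|^2=0$. So $\Sigma$ is a round sphere.

\subsection{Rotational tori}

It remains to prove (\ref{sharp}). We use the classical rotational surfaces of $\mathbb S^3$ that are close to a necklace of spheres; see \cite{Per1}. Their index has been studied by separation of variables in \cite{RS} and \cite{Per2}. We derive the estimates that we need by the same method.

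\subsubsection{The surfaces and their area}

For $H\ge3$, put
$$C=H^{-3}\,,\qquad \sigma=\sqrt{1+H^2}\,,\qquad \beta=\sqrt{1-4HC-4C^2}\,.$$
Since $(1-2HC)^2-\beta^2=4C^2\sigma^2>0$, the formulas
$$r(u)^2=\frac{1-2HC+\beta\cos2\sigma u}{2\sigma^2}\,,\qquad \lambda=H+\frac{C}{r^2}$$
define smooth positive functions $r$ and $\lambda$ of period $\pi/\sigma$. Direct substitution gives
\begin{equation}\label{first}
r'^2+r^2+\lambda^2r^2=1\,,\qquad \frac{\sqrt\beta}{\sigma}\,|\cos\sigma u|\le r<\frac1\sigma\,.
\end{equation}
Let $\theta$ be a primitive of $\lambda r/(1-r^2)$, and put $\zeta=\sqrt{1-r^2}\,e^{i\theta}$. By (\ref{first}), $\gamma=(\zeta,r)$ is a unit speed curve in $\mathbb S^2\subset\C\times\R$. The map
$$x(u,v)=\big(\zeta(u),\,r(u)e^{iv}\big)\in\mathbb S^3\subset\C^2$$
is an immersion with induced metric $du^2+r^2dv^2$.

The unit normal $\nu$ of this surface is obtained by rotating the vector $n=\gamma'\times\gamma$, whose third component is $-\lambda r$. The principal curvatures are therefore $\lambda$ and $(\lambda r)'/r'=H-C/r^2$. So the mean curvature is $H$, and the potential $V=|A|^2+2$ satisfies
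\begin{equation}\label{Vbound}
r^2V=2\Big(\sigma^2r^2+\frac{C^2}{r^2}\Big)\le2(r^2+\lambda^2r^2)\le2\,.
\end{equation}

Let $\alpha(H)$ be the increment of $\theta$ over one period of $r$. It depends continuously on $H$. From (\ref{first}) we have $Hr\le\theta'\le(1-r^2)^{-1/2}\le\sigma/H$ and
\begin{equation}\label{length}
\int_0^{\pi/\sigma}r\,du\ge\frac{2\sqrt\beta}{\sigma^2}\,.
\end{equation}
Hence
$$\frac{2H\sqrt\beta}{\sigma^2}\le\alpha(H)\le\frac\pi H\,.$$
For every large $m$ we can therefore choose $H$, comparable to $m$, with $\alpha(H)=2\pi/m$. The curve $\gamma$ then closes up after $m$ periods, while $\theta$ increases monotonically by $2\pi$. We obtain an embedded torus $\Sigma_m$. Since $\beta=1-O(m^{-2})$, inequality (\ref{length}) gives
$$W(\Sigma_m)=2\pi m\,\sigma^2\int_0^{\pi/\sigma}r\,du\ge4\pi m\sqrt\beta=4\pi m-O(1/m)\,.$$

\subsubsection{The index}

On the Fourier mode $e^{ijv}$, $j\in\mathbb Z$, the Jacobi operator of $\Sigma_m$ acts as
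$$J_j=-\frac1r\frac d{du}\,r\frac d{du}+\frac{j^2}{r^2}-V$$
on functions of period $m\pi/\sigma$. Recall Sturm's theorem for periodic problems (\cite{CL}, Chapter 8): the eigenvalues satisfy $\mu_0<\mu_1\le\mu_2<\mu_3\le\mu_4<\cdots$, and the real eigenfunctions for $\mu_{2l-1}$ and $\mu_{2l}$ have exactly $2l$ zeros in a period.

By (\ref{Vbound}), $J_j$ is positive for $|j|\ge2$.

The components of $x\wedge\nu$ are Jacobi fields, since they are induced by rotations of $\mathbb S^3$. As $\gamma\times n=\gamma'$, these fields include $r'$, $\Re\zeta'\cos v$ and $\Im\zeta'\cos v$. Thus
$$J_0\,r'=0\,,\qquad J_{\pm1}\,\zeta'=0\,.$$
The function $r'$ has $2m$ zeros, so $J_0$ has at most $2m$ negative eigenvalues.

Next, $\Im(\zeta'/\zeta)=\theta'>0$. Hence $\zeta'$ does not vanish, and it has the same winding number as $\zeta$, namely one. The Wronskian $r\,\Im(\overline{\zeta'}\zeta'')$ is constant, so the argument of $\zeta'$ is strictly monotone. It follows that $\Re\zeta'$ and $\Im\zeta'$ are independent eigenfunctions with two zeros each. Therefore $\mu_1=\mu_2=0$ for $J_{\pm1}$, and each of these two operators has exactly one negative eigenvalue.

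Adding the contributions gives $\Ind(\Sigma_m)\le2m+2$. This completes the proof of Theorem \ref{main}.

\section{General ambient metrics}

Let now $\Sigma$ be a closed connected oriented surface, immersed two-sidedly with constant mean curvature $H$ in an arbitrary Riemannian three-manifold. Denote the unit normal by $\nu$, and the ambient Ricci and scalar curvatures by $\Ric$ and $R$. The index is the number of negative eigenvalues of $-\Delta-V$, where
$$V=|A|^2+\Ric(\nu,\nu)\,.$$
The ambient sectional curvature of the tangent plane of $\Sigma$ is $\frac12R-\Ric(\nu,\nu)$. The Gauss equation thus becomes
$$V=4H^2+R-\Ric(\nu,\nu)-2K\,.$$
Integrating this relation and applying Proposition \ref{schr}, we obtain the following statement.

\begin{theorem}\label{general}
For every closed connected oriented two-sided surface of constant mean curvature $H$ in a Riemannian three-manifold,
$$\int_\Sigma\big(4H^2+R-\Ric(\nu,\nu)\big)\le8\pi\,(\Ind(\Sigma)+1)\,.$$
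In particular, if the ambient manifold satisfies $\Ric\ge2c$, then
$$(H^2+c)\Area(\Sigma)\le2\pi\,(\Ind(\Sigma)+1)\,.$$
\end{theorem}

The second inequality follows from the first because $R-\Ric(\nu,\nu)$ is the trace of $\Ric$ over the tangent plane of $\Sigma$.

\end{document}
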